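\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\nn}{\mathbb N}
\newcommand{\rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cconv}{\overline{\operatorname{conv}}\,}

\begin{document}

\title[Szlenk index of the dual and coarse Lipschitz embeddings]{The Szlenk index of the dual and coarse Lipschitz embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space with nontrivial type which coarse Lipschitz embeds into a separable reflexive asymptotically uniformly convex space has an equivalent asymptotically uniformly convex norm. We also characterize this renorming property metrically among the separable reflexive spaces with nontrivial type. No unconditionality is assumed. The result is quantitative: the power type of the Szlenk index of the dual and the asymptotic lower $\ell_q$ estimates are preserved with no loss in the exponent. We deduce that, for $1<p<\infty$, the class of separable reflexive asymptotic-$\ell_p$ spaces is stable under uniform homeomorphisms.
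\end{abstract}

\maketitle

\section{Introduction and notation}

We study how much of the Szlenk index of the dual of a reflexive space $X$ is determined by the large scale metric structure of $X$. All Banach spaces are real and infinite dimensional, and $B_X$ is the closed unit ball of $X$. For a weak$^*$-compact set $K\subset X^*$ and $\eps\ge 0$, let $s_\eps(K)$ be the set of points of $K$ all of whose relative weak$^*$ neighborhoods have diameter at least $\eps$. Iterating, with intersections at limit ordinals, gives the sets $s_\eps^\alpha(K)$. For $\eps>0$, $Sz(X,\eps)$ is the least ordinal $\alpha$ with $s^\alpha_\eps(B_{X^*})=\emptyset$, and the Szlenk index of $X$ is $Sz(X)=\sup_{\eps>0}Sz(X,\eps)$. By compactness, $Sz(X)\le\omega$ means that $Sz(X,\eps)$ is finite for every $\eps>0$.

Let $X$ be separable and reflexive. By a theorem of Knaust, Odell and Schlumprecht \cite{KOS}, $Sz(X)\le\omega$ if and only if $X$ has an equivalent asymptotically uniformly smooth (AUS) norm. Dually, $Sz(X^*)\le\omega$ if and only if $X$ has an equivalent asymptotically uniformly convex (AUC) norm. Neither index controls the other. Indeed, Causey and Lancien \cite{CL} realized every countable value of the Szlenk index by a reflexive space whose dual has index $\omega$.

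The nonlinear theories of these two conditions have developed unequally. Godefroy, Kalton and Lancien \cite{GKL} proved that the condition $Sz(X)\le\omega$ and its power type are preserved by uniform homeomorphisms. Causey, Fovelle and Lancien \cite{CFL} obtained the same for asymptotic upper $\ell_p$ estimates. On the side of $Sz(X^*)$, Kalton \cite{K13b} transferred lower estimates through coarse Lipschitz embeddings for spreading models, that is, for sequences rather than trees. Baudier, Kalton and Lancien \cite{BKL} showed that the reflexive spaces satisfying both $Sz(X)\le\omega$ and $Sz(X^*)\le\omega$ form a class stable under such embeddings. The closest result to ours is due to Baudier, Causey, Dilworth, Kutzarova, Randrianarivony, Schlumprecht and Zhang \cite{Diamonds}. They characterized AUC renormability by the exclusion of the countably branching diamonds, for reflexive spaces with an unconditional asymptotic structure. That method cannot work without unconditionality. Diamonds only detect a midpoint version of AUC, and a reflexive space which excludes them but has no equivalent AUC norm was recently constructed in \cite{OAI}. We refer to \cite{BL} for an account of the subject.

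Our first theorem requires no unconditionality. The asymptotic estimates that it mentions are defined at the end of this section.

\begin{Thm}\label{main}
Let $X$ be a separable reflexive Banach space and let $Y$ be a Banach space which coarse Lipschitz embeds into $X$. Assume that $Y$ has nontrivial type or that $Sz(X)\le\omega$. Then $Y$ is reflexive and, for $1<q<\infty$, the following hold.

(i) If $Sz(X^*)\le\omega$, then $Sz(Y^*)\le\omega$.

(ii) If $Sz(X^*,\eps)=O(\eps^{-q})$, then $Sz(Y^*,\eps)=O(\eps^{-q})$.

(iii) If $X$ satisfies asymptotic lower $\ell_q$ estimates, then so does $Y$.
\end{Thm}

When $Sz(X)\le\omega$, statement (i) is the theorem of \cite{BKL} quoted above. Type passes from $X$ to $Y$ by Ribe's theorem (see \cite{BL}). So the separable reflexive AUC renormable spaces with nontrivial type form a class stable under coarse Lipschitz embeddings. Statements (ii) and (iii) have content even for superreflexive spaces. They lead to the following analogue, for $1<p<\infty$, of the rigidity of reflexive asymptotic-$c_0$ spaces \cite{BLMS}.

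\begin{Thm}\label{lp}
Let $1<p<\infty$. A Banach space which is uniformly homeomorphic, or merely coarse Lipschitz equivalent, to a separable reflexive asymptotic-$\ell_p$ space is reflexive and asymptotic-$\ell_p$.
\end{Thm}

One cannot replace ``asymptotic-$\ell_p$'' by ``isomorphic to a subspace of an $\ell_p$-sum of finite dimensional spaces''. Kalton \cite{K13a} showed that this smaller class is not stable under uniform homeomorphisms.

Both theorems come from a comparison of iterated Szlenk derivations. When $X$ is reflexive we identify it with $X^{**}$, so that $s_\eps$ acts on the weakly compact subsets of $X$. A \emph{profile} of $X$ is an element of one of the sets
$$\Theta_k(X)=\big\{\theta\in[0,2]^k:\ s_{\theta_1}s_{\theta_2}\cdots s_{\theta_k}(B_X)\neq\emptyset\big\},\qquad k\in\nn.$$
We also need a weak form of the Banach--Saks property. For $N\in\nn$ put
$$\beta_N(Y)=\sup_{(y_n)}\ \inf_{n_1<\dots<n_N}\frac1N\|y_{n_1}+\dots+y_{n_N}\|,$$
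where $(y_n)$ runs through the weakly null sequences in $B_Y$. We say that $Y$ has the \emph{uniform weak Banach--Saks property} if $\beta_N(Y)<1$ for some $N$. This holds if $Y$ has nontrivial type, and also if $Y$ is separable and reflexive with $Sz(Y)\le\omega$ (Lemma \ref{BS}).

\begin{Thm}\label{profiles}
Let $X$ and $Y$ be separable reflexive Banach spaces and let $k\in\nn$.

(i) If $Y$ has the uniform weak Banach--Saks property and coarse Lipschitz embeds into $X$ with distortion $D$, then $\Theta_k(Y)\subset 48D\,\cconv\Theta_k(X)$.

(ii) If there is a coarse Lipschitz equivalence from $X$ to $Y$ with distortion $D$, then $\Theta_k(Y^*)\subset 18D\,\cconv\Theta_k(X^*)$.
\end{Thm}

Part (i) is the main point. Part (ii) is a version with arbitrary weights of the results of \cite{GKL,CFL}, and like them it rests on the Gorelik principle.

The proof of (i) also gives a metric characterization. Fix $N\in\nn$ and $\eta>0$. Let $F_0$ be an edge of length $1$, whose ends we call its poles. To build the weighted graph $F_{j+1}$, start from the countably branching tree of height $N$ and take its root as first pole. Replace every edge by a copy of $F_j$ scaled by $1/N$, with first pole at the parent. Then add a second pole, joined to the first by an edge of length $1$ and to every leaf by an edge of length $\eta$. Two vertices are \emph{twins of generation $i$} if they are distinct children of the same vertex in one of the trees whose edges were given length $N^{-i}$. Let $\Phi_k$ be the graph $F_k$ built with $N=2^k$ and $\eta=k^{-2}$, with its path metric.

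\begin{Thm}\label{metric}
Let $X$ be a separable reflexive Banach space with the uniform weak Banach--Saks property, for instance with nontrivial type. The following are equivalent.

(i) $X$ has no equivalent AUC norm.

(ii) There is $\theta>0$ such that, for all large $k$, some $1$-Lipschitz map $\varphi:\Phi_k\to X$ satisfies $\|\varphi(u)-\varphi(v)\|\ge\theta\,2^{-ki}$ for all twins $u,v$ of generation $i$, $1\le i\le k$.
\end{Thm}

These graphs are a variation on the parasol graphs of \cite{DKR}. Lower bounds imposed only on specified pairs of points appear in the work of Ostrovskii \cite{Ostrovskii} and of Basset, Lancien and Proch\'azka \cite{BLP}. The idea behind our graphs is as follows. If $y_n\to y$ weakly, a diamond replaces a segment in the direction $y$ by two steps in the directions $y_n$ and $2y-y_n$. Without unconditionality, the second direction cannot be controlled when this is iterated. We use instead $N$ steps in the directions $y_{n_1},\dots,y_{n_N}$. The resulting path does not close up, but it almost does.

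Section 2 contains the linear preliminaries. Theorems \ref{profiles}(i), \ref{main} and \ref{metric} are proved in section 3, and Theorems \ref{profiles}(ii) and \ref{lp} in section 4.

\medskip
It remains to fix the terminology. A map $f:Y\to X$ is a \emph{coarse Lipschitz embedding with distortion $D$} if there are $A,B>0$ such that
\begin{equation}\label{CL}
\frac AD\|y-y'\|-B\le\|f(y)-f(y')\|\le A\|y-y'\|+B\qquad(y,y'\in Y).
\end{equation}
In this case $Y$ is separable whenever $X$ is. The map $f$ is a \emph{coarse Lipschitz equivalence} if moreover every point of $X$ is within a fixed distance of $f(Y)$. Every uniform homeomorphism between Banach spaces is such an equivalence (see \cite{BL}).

The modulus of asymptotic uniform convexity of $X$ is
$$\overline\delta_X(t)=\inf_{\|x\|=1}\ \sup_{\dim X/Z<\infty}\ \inf_{z\in Z,\,\|z\|=1}\|x+tz\|-1,$$
where the subspaces $Z$ are closed. The norm is AUC if $\overline\delta_X(t)>0$ for all $t>0$. We use this notion only through the theorem of \cite{KOS} recalled above.

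Let $[\nn]^{\le k}$ be the set of increasing sequences of integers of length at most $k$, including the empty one. For such a sequence $E$, $|E|$ is its length, $E|i$ its initial segment of length $i$, and $(E,n)$ its extension by an integer $n>\max E$. A \emph{weakly null tree} of height $k$ is a family $(x_E)$, indexed by the nonempty $E\in[\nn]^{\le k}$, such that $(x_{(E,n)})_n$ is weakly null whenever $|E|<k$. Its \emph{branches} are the sequences $(x_{E|i})_{i=1}^k$ with $|E|=k$.

A separable reflexive space $X$ satisfies \emph{asymptotic lower $\ell_p$ estimates} if there is $C$ such that every normalized weakly null tree, of any finite height, has a branch $(x_i)$ with $\|a\|_p\le C\|\sum a_ix_i\|$ for all scalars $a=(a_i)$. It satisfies \emph{asymptotic upper $\ell_p$ estimates} if the same holds with the inequality $\|\sum a_ix_i\|\le C\|a\|_p$. It is \emph{asymptotic-$\ell_p$} if it satisfies both. This agrees with the definition of Maurey, Milman and Tomczak-Jaegermann \cite{MMT} (see \cite{OS}).

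Finally, we shall use the following two known results.

\begin{Thm}\label{known}
Assume that $Y$ coarse Lipschitz embeds into a separable reflexive space $X$.

(i) {\rm(Kalton \cite{K07})} If $Y$ has nontrivial type, then $Y$ is reflexive.

(ii) {\rm(Baudier--Kalton--Lancien \cite{BKL})} If $Sz(X)\le\omega$, then $Y$ is reflexive. If in addition $Sz(X^*)\le\omega$, then $Sz(Y)\le\omega$ and $Sz(Y^*)\le\omega$.
\end{Thm}

\section{Profiles of a reflexive space}

In this section $X$ is separable and reflexive, so its weakly compact subsets are weakly metrizable. Most of the material is a variation on familiar arguments (see \cite{GKL,Causey,MMT}). We prove it in the form that we need.

\subsection{Elementary facts}\

\begin{Lem}\label{elem}
Let $K\subset X$ be weakly compact and let $\eps\ge0$.

(i) Every $x\in s_\eps(K)$ is the weak limit of a sequence $(x_n)$ in $K$ such that $\|x_n-x\|\ge\eps/3$ and $\|x_n-x_m\|\ge\eps/3$ for all $m\ne n$.

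(ii) If $x_n\in K$, $x_n\to x$ weakly and $\liminf\|x_n-x\|\ge\eps$, then $x\in s_\eps(K)$.

(iii) Let $(x_n)$ be bounded in $X$, with $\|x_n-x_m\|\ge\eps$ for $m\neq n$. After passing to a subsequence, there is a weakly null sequence $(z_n^*)$ in $B_{X^*}$ such that $\liminf z_n^*(x_n)\ge\eps/4$.
\end{Lem}

\begin{proof}
(i) If $\eps=0$, take $x_n=x$. Otherwise every weak neighborhood of $x$ contains a point of $K$ at distance more than $\eps/3$ from $x$. This gives a sequence $(x_n)$ of such points converging weakly to $x$. Since $\liminf_m\|x_n-x_m\|\ge\|x_n-x\|>\eps/3$, it has an $\eps/3$-separated subsequence.

(ii) is immediate from the definition.

(iii) We may assume that $x_n\to x$ weakly and that $\|x_n-x\|\ge\eps/2$ for all $n$. Pick $w_n^*\in B_{X^*}$ with $w_n^*(x_n-x)=\|x_n-x\|$. We may also assume that $w_n^*\to w^*$ weakly. Then $z_n^*=\frac12(w_n^*-w^*)$ is weakly null and $z_n^*(x_n)=\frac12\|x_n-x\|+o(1)$.
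\end{proof}

The set $s_\eps(K)$ increases with $K$ and decreases with $\eps$, and $s_0(K)=K$. Hence a profile remains a profile when some of its entries are decreased or deleted. By definition,
\begin{equation}\label{const}
(\eps,\dots,\eps)\in\Theta_k(X)\iff Sz(X^*,\eps)>k.
\end{equation}
It follows that every profile $\theta$ of $X$ satisfies
\begin{equation}\label{count}
|\{i:\theta_i\ge\eps\}|<Sz(X^*,\eps)\qquad(\eps>0).
\end{equation}
For $b\in[0,\infty)^k$ we put
$$\sigma_X(b)=\sup\Big\{\sum_{i=1}^kb_i\theta_i:\ \theta\in\Theta_k(X)\Big\},$$
and we write $\mathbf 1_k=(1,\dots,1)\in\rr^k$.

\begin{Lem}\label{support}
(i) $Sz(X^*)\le\omega$ if and only if $\sigma_X(\mathbf 1_k)=o(k)$.

(ii) For $1<q<\infty$, $Sz(X^*,\eps)=O(\eps^{-q})$ if and only if $\sigma_X(\mathbf 1_k)=O(k^{1-1/q})$.

(iii) Let $\theta\in[0,\infty)^k$ and $C>0$. If $\sum b_i\theta_i\le C\sigma_X(b)$ for all $b\in[0,\infty)^k$, then $\theta\in C\,\cconv\Theta_k(X)$.
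\end{Lem}

\begin{proof}
By \eqref{const}, $Sz(X^*,\eps)>k$ implies $k\eps\le\sigma_X(\mathbf 1_k)$. This gives the ``if'' parts of (i) and (ii). If $Sz(X^*,\eps)$ is finite, \eqref{count} gives $\sigma_X(\mathbf 1_k)\le k\eps+2Sz(X^*,\eps)$, which completes (i). If $Sz(X^*,\eps)\le C\eps^{-q}$ for $0<\eps\le2$, then by \eqref{count} the $m$-th largest entry of a profile is at most $(C/m)^{1/q}$. Summing over $m\le k$ completes (ii).

For (iii), let $b\in\rr^k$ and let $b^+$ be its positive part. Since entries of a profile may be replaced by $0$, the supremum of $\langle b,\cdot\rangle$ on $\Theta_k(X)$ equals $\sigma_X(b^+)$. Moreover $\langle b,\theta\rangle\le\langle b^+,\theta\rangle\le C\sigma_X(b^+)$. We conclude by the separation theorem.
\end{proof}

\subsection{Potentials}\

Fix $b\in[0,\infty)^k$. The \emph{potentials} associated with $X$ and $b$ are the functions $\tau_0,\dots,\tau_k$ defined on $X^*$ by
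$$\tau_j(x^*)=\sup\Big\{x^*(x)+\sum_{i>j}b_i\theta_i:\ \theta_{j+1},\dots,\theta_k\in[0,2],\ x\in s_{\theta_{j+1}}\cdots s_{\theta_k}(B_X)\Big\}.$$
Thus $\tau_k(x^*)=\|x^*\|$ and $\tau_0(0)=\sigma_X(b)$. They play the role of the equivalent norms used in \cite{GKL,Causey}.

\begin{Lem}\label{potential}
If $1\le j\le k$, $x^*\in X^*$ and $(z_n^*)$ is weakly null in $B_{X^*}$, then
$$\limsup_n\tau_j(x^*+b_jz_n^*)\le\tau_{j-1}(x^*).$$
\end{Lem}

\begin{proof}
Pass to a subsequence along which the upper limit is a limit $\ell$. Choose $\theta^n_{j+1},\dots,\theta^n_k$ and $x_n\in s_{\theta^n_{j+1}}\cdots s_{\theta^n_k}(B_X)$ which attain $\tau_j(x^*+b_jz_n^*)$ up to $1/n$. We may assume that $x_n\to x$ weakly, that $\theta_i^n\to\theta_i$ for $i>j$, and that $\|x_n-x\|$ tends to some $\theta_j\in[0,2]$. Since $z_n^*(x_n)\le\|x_n-x\|+z_n^*(x)$ and $z_n^*(x)\to0$, we get
$$\ell\le x^*(x)+\sum_{i\ge j}b_i\theta_i.$$
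Let $0<\lambda<1$. For $n$ large, $x_n$ belongs to $K=s_{\lambda\theta_{j+1}}\cdots s_{\lambda\theta_k}(B_X)$. So $x\in s_{\lambda\theta_j}(K)$ by Lemma \ref{elem}(ii), and $x^*(x)+\lambda\sum_{i\ge j}b_i\theta_i\le\tau_{j-1}(x^*)$. Let $\lambda$ tend to $1$.
\end{proof}

We can apply this lemma to $X^*$, whose potentials are defined on $X$. Choosing the nodes of a branch one after the other, we obtain the following. For every $a\in\rr^k$ and $\eps>0$, every weakly null tree of height $k$ in $B_X$ has a branch $(x_i)$ such that
\begin{equation}\label{branch}
\Big\|\sum_{i=1}^ka_ix_i\Big\|\le\sigma_{X^*}(|a_1|,\dots,|a_k|)+\eps.
\end{equation}

\begin{Prop}\label{dictionary}
Let $1<p<\infty$ and let $p'$ be the conjugate exponent.

(i) $X$ satisfies asymptotic lower $\ell_p$ estimates if and only if the profiles of $X$ are bounded in $\ell_p$.

(ii) $X$ satisfies asymptotic upper $\ell_p$ estimates if and only if the profiles of $X^*$ are bounded in $\ell_{p'}$.
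\end{Prop}

\begin{proof}
To establish lower or upper estimates, it is enough to find a suitable branch for each fixed $a$ in the unit sphere of $\ell_p^k$. Indeed, Ramsey's theorem then gives an infinite subset of $\nn$ on which all branches are suitable for $a$. Doing this successively for all $a$ in a fine finite net of the sphere gives branches which work for all $a$, with twice the constant.

(i) Assume that the profiles of $X$ have $\ell_p$ norm at most $C$. Let $(x_E)$ be a normalized weakly null tree of height $k$ and let $\|a\|_p=1$. Suppose that the vectors $u_E=2C\sum_{i\le|E|}a_ix_{E|i}$ belong to $B_X$ whenever $|E|=k$. Lemma \ref{elem}(ii) and a downward induction on $|E|$ show that $(2C|a_i|)_{i=1}^k$ is a profile, which is impossible. So some branch satisfies $\|\sum a_ix_i\|\ge1/(2C)$.

Conversely, assume lower estimates with constant $C$ and let $\theta\in\Theta_k(X)$. We may assume that all $\theta_i$ are positive. By Lemma \ref{elem}(i) there is $(u_E)_{E\in[\nn]^{\le k}}$ in $B_X$ with $u_{(E,n)}\to u_E$ weakly and $\|u_{(E,n)}-u_E\|\ge\theta_{|E|+1}/3$. The normalized differences form a weakly null tree. The lower estimate on one of its branches gives $\|\theta\|_p/3\le C\|u_E-u_\emptyset\|\le2C$.

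(ii) If the profiles of $X^*$ are bounded in $\ell_{p'}$, the upper estimates follow from \eqref{branch} and H\"older's inequality.

Conversely, assume upper estimates with constant $C$, and let $\theta\in\Theta_k(X^*)$ have positive entries. We construct functionals $u_E^*\in s_{\theta_{|E|+1}}\cdots s_{\theta_k}(B_{X^*})$ and a normalized weakly null tree $(x_E)$ in $X$ such that
\begin{equation}\label{pairing}
u_E^*(x_{E|i})>\theta_i/13\qquad(1\le i\le|E|).
\end{equation}
Suppose that $u_E^*$ is chosen and that $j=|E|+1\le k$. Parts (i) and (iii) of Lemma \ref{elem}, applied in $X^*$, give a sequence $u^*_{(E,n)}$ in $s_{\theta_{j+1}}\cdots s_{\theta_k}(B_{X^*})$ converging weakly to $u_E^*$, and a weakly null sequence $x_{(E,n)}$ in $B_X$, such that $\liminf u^*_{(E,n)}(x_{(E,n)})\ge\theta_j/12$. After discarding finitely many terms and relabeling, \eqref{pairing} holds for all $(E,n)$. The norms of the $x_{(E,n)}$ are bounded below, so we may normalize them. This completes the construction.

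On a branch satisfying the upper estimate, \eqref{pairing} yields $\sum b_i\theta_i\le13C\|b\|_p$ for all $b\in[0,\infty)^k$. Hence $\|\theta\|_{p'}\le13C$.
\end{proof}

\subsection{The uniform weak Banach--Saks property}\

If $\beta>\beta_N(X)$, then every weakly null sequence in $B_X$ has a subsequence all of whose averages of $N$ distinct terms have norm less than $\beta$. This follows from Ramsey's theorem, since by the definition of $\beta_N(X)$ no subsequence can have all these averages of norm at least $\beta$.

\begin{Lem}\label{BS}
(i) If $X$ has the uniform weak Banach--Saks property, then $\beta_N(X)=O(N^{-c})$ for some $c>0$.

(ii) If $X$ has nontrivial type, or if $Sz(X)\le\omega$, then $X$ has the uniform weak Banach--Saks property.
\end{Lem}

\begin{proof}
(i) Write $\beta_N=\beta_N(X)$. The sequence $(N\beta_N)$ is clearly subadditive. We also have $\beta_{MN}\le\beta_M\beta_N$. Indeed, let $\beta>\beta_N$ and take a subsequence as above. Its successive averages of length $N$, divided by $\beta$, form a weakly null sequence in $B_X$, to which we apply the definition of $\beta_M$. Now fix $N_0\ge2$ with $\beta_{N_0}<1$. If $N\ge N_0^{2m}$, the Euclidean division of $N$ by $N_0^m$ gives $\beta_N\le\beta_{N_0}^m+N_0^{-m}$. This proves (i).

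(ii) Assume that $X$ has type $p>1$ with constant $T$, and let $(x_n)$ be weakly null in $B_X$. We may assume that it is bounded away from $0$. Then a subsequence generates a $2$-unconditional spreading model $(e_i)$, whose span is finitely representable in $X$ (see \cite{BeLa}). So $\|e_1+\dots+e_N\|\le2TN^{1/p}$, and $N\beta_N\le2TN^{1/p}$.

If $Sz(X)\le\omega$, then \eqref{branch} and Lemma \ref{support}(i) give $N\beta_N\le\sigma_{X^*}(\mathbf 1_N)=o(N)$.
\end{proof}

\section{Coarse Lipschitz embeddings}

\subsection{Fans}\

We now describe a metric substitute for profiles.

\begin{Def}
Fix parameters $\eta>0$ and $N\in\nn$. Let $(M,d)$ be a metric space, let $u,v\in M$ and let $r>0$. We say that $(u,v)$ spans a \emph{$\theta$-fan at scale $r$}, for a finite sequence $\theta$ of nonnegative numbers, according to the following recursion.

If $\theta$ is empty, this means that $d(u,v)\le r$. If $\theta=(\theta_1,\dots,\theta_k)$ with $k\ge1$, it means that $d(u,v)\le r$ and that there is a family $(z_E)_{E\in[\nn]^{\le N}}$ in $M$, with $z_\emptyset=u$, such that:

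(F1) each pair $(z_E,z_{(E,n)})$ spans a $(\theta_2,\dots,\theta_k)$-fan at scale $r/N$;

(F2) $d(z_{(E,m)},z_{(E,n)})\ge\theta_1r/N$ whenever $m\ne n$;

(F3) $d(z_E,v)\le\eta r$ whenever $|E|=N$.
\end{Def}

Unwinding the recursion, we see that $M$ contains a $\theta$-fan at scale $1$ exactly when there is a $1$-Lipschitz map from the graph $F_k$ into $M$ which keeps twins of generation $i$ at distance at least $\theta_iN^{-i}$.

Our first step shows that profiles produce fans.

\begin{Prop}\label{build}
Let $Y$ be separable and reflexive, and assume that $2\beta_N(Y)<\eta$. If $y\in s_{\theta_1}\cdots s_{\theta_k}(B_Y)$, then for all $u\in Y$ and $r>0$ the pair $(u,u+ry)$ spans a $(\theta/3)$-fan at scale $r$ with parameters $(\eta,N)$.
\end{Prop}

\begin{proof}
We argue by induction on $k$. We always have $\|ry\|\le r$, which settles the case $k=0$. Let $k\ge1$. By Lemma \ref{elem}(i), $y$ is the weak limit of a $\theta_1/3$-separated sequence $(y_n)$ in $s_{\theta_2}\cdots s_{\theta_k}(B_Y)$. The sequence $(\frac12(y_n-y))$ is weakly null in $B_Y$. Passing to a subsequence, we may therefore assume that
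\begin{equation}\label{close}
\Big\|\frac1N\sum_{n\in E}y_n-y\Big\|\le\eta\qquad(|E|=N).
\end{equation}
Put $z_E=u+\frac rN\sum_{n\in E}y_n$. Then $z_{(E,n)}=z_E+\frac rNy_n$. So (F1) is the induction hypothesis, (F2) is the separation of $(y_n)$, and (F3) is \eqref{close}.
\end{proof}

The second step shows that fans survive coarse Lipschitz embeddings. Here it is essential that the same $N$ is used throughout a fan, so that only finitely many scales are involved.

\begin{Lem}\label{transfer}
Let $f:Y\to X$ satisfy \eqref{CL}, and fix $\eta$, $N$ and $\theta\in[0,\infty)^k$. If $r$ is large enough and $(u,v)$ spans a $\theta$-fan at scale $r$ in $Y$, then $(f(u),f(v))$ spans a $\frac{\theta}{4D}$-fan at scale $2Ar$ in $X$, with the same parameters.
\end{Lem}

\begin{proof}
All the inequalities defining the fan have one of the forms
$$d\le\rho,\qquad d\le\eta\rho,\qquad d\ge\theta_i\rho,$$
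with $\rho\in\{r,r/N,\dots,r/N^k\}$. Those with $\theta_i=0$ are vacuous. Take $r$ so large that, for all these $\rho$, we have $B\le A\rho\min(1,\eta)$ and $B\le A\theta_i\rho/(2D)$ whenever $\theta_i>0$. By \eqref{CL}, the images under $f$ then satisfy respectively
$$d\le2A\rho,\qquad d\le\eta\cdot2A\rho,\qquad d\ge\frac{\theta_i}{4D}\cdot2A\rho.\qedhere$$
\end{proof}

The last step recovers information on the profiles from a fan. It is valid in every separable reflexive space, and its conclusion does not depend on $N$.

\begin{Prop}\label{obstruction}
Let $X$ be separable and reflexive. Assume that $X$ contains a $\theta$-fan, at some scale, with $\theta\in[0,\infty)^k$ and parameters $(\eta,N)$. Then for all $b\in[0,\infty)^k$,
$$\sum_{i=1}^kb_i\theta_i\le4\sigma_X(b)+4k\eta\sum_{i=1}^kb_i.$$
\end{Prop}

\begin{proof}
Let $\tau_0,\dots,\tau_k$ be the potentials associated with $X$ and $b$. We prove the following statement by downward induction on $j\in\{0,\dots,k\}$. If $(u,v)$ spans a $(\theta_{j+1},\dots,\theta_k)$-fan at scale $r$, then for all $x^*\in X^*$,
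\begin{equation}\label{ind}
\frac{x^*(v-u)}r+\frac14\sum_{i>j}b_i\theta_i\le\tau_j(x^*)+(k-j)\eta\Big(\|x^*\|+\sum_{i>j}b_i\Big).
\end{equation}
The proposition is the case $j=0$, $x^*=0$. For $j=k$, \eqref{ind} holds because $\|v-u\|\le r$ and $\tau_k(x^*)=\|x^*\|$.

Assume \eqref{ind} for some $j\ge1$. Let $(u,v)$ span a $(\theta_j,\dots,\theta_k)$-fan at scale $r$, witnessed by $(z_E)$. Fix $x^*\in X^*$ and put
$$T=\tau_{j-1}(x^*)-\frac14\sum_{i\ge j}b_i\theta_i+(k-j)\eta\Big(\|x^*\|+\sum_{i\ge j}b_i\Big).$$
Fix $E$ with $|E|<N$ and let $x_n=\frac Nr(z_{(E,n)}-z_E)$. By (F1) and (F2), $(x_n)$ is a $\theta_j$-separated sequence in $B_X$. By Lemma \ref{elem}(iii), along a subsequence there is a weakly null sequence $(z_n^*)$ in $B_{X^*}$ with $\liminf z_n^*(x_n)\ge\theta_j/4$. We apply \eqref{ind} to the pair $(z_E,z_{(E,n)})$, at scale $r/N$, and to the functional $x^*+b_jz_n^*$, whose norm is at most $\|x^*\|+b_j$. This gives
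\begin{multline*}
x^*(x_n)+b_jz_n^*(x_n)+\frac14\sum_{i>j}b_i\theta_i\\
\le\tau_j(x^*+b_jz_n^*)+(k-j)\eta\Big(\|x^*\|+\sum_{i\ge j}b_i\Big).
\end{multline*}
By Lemma \ref{potential}, $\limsup x^*(x_n)\le T$ along our subsequence.

Let $\eps>0$. We have shown that every $E$ with $|E|<N$ has an extension $(E,n)$ such that
$$x^*(z_{(E,n)}-z_E)\le\frac rN(T+\eps).$$
Starting from $E=\emptyset$ and taking $N$ such steps, we reach some $E$ of length $N$ with $x^*(z_E-u)\le r(T+\eps)$. By (F3),
$$\frac{x^*(v-u)}r\le T+\eps+\eta\|x^*\|.$$
Letting $\eps$ tend to $0$, we obtain \eqref{ind} for $j-1$.
\end{proof}

\subsection{Proofs of Theorems \ref{profiles}(i), \ref{main} and \ref{metric}}\

\begin{proof}[Proof of Theorem \ref{profiles}(i)]
Let $\theta\in\Theta_k(Y)$ and $\eta>0$. By Lemma \ref{BS}(i) there is $N$ with $2\beta_N(Y)<\eta$. By Proposition \ref{build}, $Y$ contains $(\theta/3)$-fans with parameters $(\eta,N)$ at every scale. By Lemma \ref{transfer}, $X$ contains a $\frac\theta{12D}$-fan with the same parameters. We apply Proposition \ref{obstruction} and let $\eta$ tend to $0$. This gives
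$$\sum_{i=1}^kb_i\theta_i\le48D\,\sigma_X(b)\qquad(b\in[0,\infty)^k),$$
and Lemma \ref{support}(iii) concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $Y$ is separable, and it is reflexive by Theorem \ref{known}. Each of the assumptions in (i), (ii) and (iii) implies that $Sz(X^*)\le\omega$. For (iii), this follows from Proposition \ref{dictionary}(i) and \eqref{const}. So, by Theorem \ref{known}(ii), either $Y$ has nontrivial type or $Sz(Y)\le\omega$. In both cases $Y$ has the uniform weak Banach--Saks property by Lemma \ref{BS}(ii), and Theorem \ref{profiles}(i) applies.

In particular $\sigma_Y(\mathbf 1_k)\le48D\,\sigma_X(\mathbf 1_k)$ for all $k$, so (i) and (ii) follow from Lemma \ref{support}. Statement (iii) follows from Proposition \ref{dictionary}(i), because the balls of $\ell_q^k$ are closed and convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
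Condition (ii) says that, for all large $k$, $X$ contains a $(\theta\mathbf 1_k)$-fan at scale $1$ with parameters $(k^{-2},2^k)$. By \cite{KOS}, condition (i) says that $Sz(X^*)>\omega$.

Assume (i). By \eqref{const} there is $\eps>0$ such that $\eps\mathbf 1_k\in\Theta_k(X)$ for all $k$. By Lemma \ref{BS}(i), $2\beta_{2^k}(X)<k^{-2}$ for all large $k$. So Proposition \ref{build} gives (ii) with $\theta=\eps/3$.

Assume (ii). Proposition \ref{obstruction} with $b=\mathbf 1_k$ gives $k\theta\le4\sigma_X(\mathbf 1_k)+4$ for all large $k$. By Lemma \ref{support}(i), $Sz(X^*)>\omega$.
\end{proof}

\begin{Remark}
The characterization has a quantitative form. Let $\Pi_k(X)$ be the set of all $\theta\in[0,\infty)^k$ such that, for every $\eta>0$, $X$ contains a $\theta$-fan with parameters $(\eta,N)$ for some $N$. This set is defined from the metric of $X$ alone. Under the assumptions of Theorem \ref{metric}, Propositions \ref{build} and \ref{obstruction} give
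$$\tfrac13\,\Theta_k(X)\subset\Pi_k(X)\subset4\,\cconv\Theta_k(X)\qquad(k\in\nn).$$
\end{Remark}

\begin{Remark}
Fans detect what diamonds miss in the reflexive space $W$ of \cite{OAI}. It is shown there that, for every $k$, $W$ contains unit vectors indexed by the countably branching tree of height $k$ with the following property: the differences between the children of a vertex and that vertex are isometrically equivalent to the canonical basis of $\ell_2$. With these vectors, the proof of Proposition \ref{build} produces $\mathbf 1_k$-fans with parameters $(N^{-1/2},N)$, for every $N$ and at every scale. By Lemma \ref{transfer}, Proposition \ref{obstruction} and Lemma \ref{support}(i), $W$ does not coarse Lipschitz embed into any separable reflexive AUC space. Yet, by \cite{OAI}, it does not contain the countably branching diamonds with bounded distortion.
\end{Remark}

\section{Coarse Lipschitz equivalences}

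\subsection{Proof of Theorem \ref{profiles}(ii)}\

Let $X$ and $Y$ be separable and reflexive, and let $f:X\to Y$ be a coarse Lipschitz equivalence with distortion $D\ge1$. Choose $g:Y\to X$ such that $f\circ g$ is at bounded distance from the identity. Using partitions of unity, we may replace $f$ and $g$ by continuous maps at bounded distance from them. After multiplying the norm of $Y$ by a constant, which does not change the profiles of $Y^*$, there is $B>0$ such that
\begin{gather*}
\|f(x)-f(x')\|\le\|x-x'\|+B,\qquad\|g(y)-g(y')\|\le D\|y-y'\|+B,\\
\|g(f(x))-x\|\le B,\qquad\|f(g(y))-y\|\le B
\end{gather*}
for all $x,x'\in X$ and $y,y'\in Y$.

The next lemma is a form of the Gorelik principle \cite{JLS,GKL}. We give the usual argument in order to have explicit constants.

\begin{Lem}\label{gorelik}
Let $w\in X$ and $t,\delta\ge0$. Let $(y_n^*)$ be weakly null in $Y^*$, with $\delta\le\|y_n^*\|\le2$. After passing to a subsequence, there is a weakly null sequence $(z_n)$ in $B_X$ such that
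$$\liminf_ny_n^*\big(f(w+tz_n)\big)\ge\frac{\delta t}{3D}-6B.$$
\end{Lem}

\begin{proof}
If $t\le6B$, take $z_n=0$. Otherwise put $s=(t-6B)/(3D)$ and $R=Ds+2B=t/3$.

Let $Z$ be a closed subspace of $X$ of finite codimension and let $Q:X\to X/Z$ be the quotient map. By the Bartle--Graves theorem, $Q$ has a continuous right inverse $\psi$ with $\|\psi(\xi)\|\le2\|\xi\|$. The set $K=f(w+\psi(RB_{X/Z}))$ is compact in $Y$. Fix $y\in sB_Y$. For $\xi\in RB_{X/Z}$, define $e(\xi)$ by
$$g\big(f(w+\psi(\xi))+y\big)=w+\psi(\xi)+e(\xi).$$
The map $e$ is continuous and $\|e(\xi)\|\le Ds+2B=R$. By Brouwer's theorem, there is $\xi\in RB_{X/Z}$ with $\xi=-Qe(\xi)$. Then $z=(\psi(\xi)+e(\xi))/t$ belongs to $B_Z$, and $f(w+tz)$ is within $B$ of $f(w+\psi(\xi))+y$. We have proved that
\begin{equation}\label{cover}
\text{for every }y\in sB_Y\text{ there is }z\in B_Z\text{ with }f(w+tz)\in y+K+B\cdot B_Y.
\end{equation}

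Now let $Z_l$ be the intersection of the kernels of the first $l$ terms of a dense sequence in $X^*$, and let $K_l$ be the corresponding compact set. Choose $n_1<n_2<\cdots$ such that $|y_{n_l}^*|\le1/l$ on $K_l$. Choose $y_l\in sB_Y$ with $y_{n_l}^*(y_l)\ge\delta s$, and let $z_l\in B_{Z_l}$ be given by \eqref{cover}. Then $(z_l)$ is weakly null and
$$y_{n_l}^*\big(f(w+tz_l)\big)\ge\delta s-2B-\frac1l\ge\frac{\delta t}{3D}-6B-\frac1l.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{profiles}(ii)]
Fix $\theta\in\Theta_k(Y^*)$ and $b\in[0,\infty)^k$. Let $\tau_0,\dots,\tau_k$ be the potentials associated with $X^*$ and $b$; they are functions on $X$. For $0\le j\le k$ put
$$L_j=s_{\theta_{j+1}}\cdots s_{\theta_k}(B_{Y^*})\qquad\text{and}\qquad S_j=\frac1{18D}\sum_{i>j}b_i\theta_i.$$
Define constants by $c_k=B$ and $c_{j-1}=2c_j+6B$. We claim that, for all $y^*\in L_j$, all $u,x\in X$ and all $r>0$,
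\begin{equation}\label{ind2}
y^*\big(f(u+rx)-f(u)\big)+rS_j\le r\tau_j(x)+c_j.
\end{equation}
For $j=k$, this follows from the upper estimate on $f$.

Assume \eqref{ind2} for some $j\ge1$, and let $y^*\in L_{j-1}=s_{\theta_j}(L_j)$. By Lemma \ref{elem}(i), there are $y_n^*\in L_j$ converging weakly to $y^*$ with $\|y_n^*-y^*\|\ge\theta_j/3$. We apply Lemma \ref{gorelik} to $(y_n^*-y^*)$, with $w=u+\frac r2x$ and $t=\frac r2b_j$. Along a subsequence, we get a weakly null sequence $(z_n)$ in $B_X$ such that the points $w_n=u+\frac r2(x+b_jz_n)$ satisfy
\begin{equation}\label{gain}
\liminf_n\,(y_n^*-y^*)\big(f(w_n)-f(u)\big)\ge\frac{rb_j\theta_j}{18D}-6B.
\end{equation}
Here we also used that $(y_n^*-y^*)(f(u))\to0$.

Note that $u+rx=w_n+\frac r2(x-b_jz_n)$, and that both $y_n^*$ and $y^*$ belong to $L_j$. We apply \eqref{ind2}, with $r/2$ in place of $r$, to $y_n^*$ on the segment from $u$ to $w_n$, and to $y^*$ on the segment from $w_n$ to $u+rx$. The sum of the two inequalities is
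\begin{multline*}
y^*\big(f(u+rx)-f(u)\big)+(y_n^*-y^*)\big(f(w_n)-f(u)\big)+rS_j\\
\le\frac r2\big(\tau_j(x+b_jz_n)+\tau_j(x-b_jz_n)\big)+2c_j.
\end{multline*}
Letting $n$ tend to infinity, and using \eqref{gain} and Lemma \ref{potential}, we obtain \eqref{ind2} for $j-1$. This proves the claim.

Since $L_0\ne\emptyset$, we may take $j=0$ and $x=0$ in \eqref{ind2}. This gives $rS_0\le r\sigma_{X^*}(b)+c_0$ for all $r>0$. Hence $\sum b_i\theta_i\le18D\,\sigma_{X^*}(b)$, and Lemma \ref{support}(iii) concludes.
\end{proof}

\subsection{Proof of Theorem \ref{lp}}\

\begin{proof}
Let $X$ be separable, reflexive and asymptotic-$\ell_p$, and let $Y$ be coarse Lipschitz equivalent to $X$. By Proposition \ref{dictionary}, the profiles of $X$ are bounded in $\ell_p$ and those of $X^*$ are bounded in $\ell_{p'}$. In particular $Sz(X)\le\omega$ by \eqref{const}. So $Y$ is separable, and it is reflexive by Theorem \ref{known}(ii).

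By Theorem \ref{profiles}(ii), the profiles of $Y^*$ are bounded in $\ell_{p'}$. Hence $Sz(Y)\le\omega$, and $Y$ has the uniform weak Banach--Saks property by Lemma \ref{BS}(ii). By Theorem \ref{profiles}(i), the profiles of $Y$ are bounded in $\ell_p$. By Proposition \ref{dictionary}, $Y$ is asymptotic-$\ell_p$.
\end{proof}

\begin{Remark}
The same argument applies to any separable reflexive space $X$ which has nontrivial type or satisfies $Sz(X)\le\omega$, and in particular to any separable superreflexive space. For such a space, the sets $\cconv\Theta_k(X)$ and $\cconv\Theta_k(X^*)$ are invariants of coarse Lipschitz equivalence, up to constants independent of $k$. By \eqref{branch} and \eqref{pairing}, their support functions are equivalent to the upper envelopes, in the sense of \cite{MMT}, of the asymptotic structures of $X^*$ and $X$ respectively. So Theorem \ref{profiles} is an asymptotic version of Ribe's theorem at the level of envelopes.

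Our method does not show that the asymptotic structure itself is invariant. Nor does it decide whether Theorem \ref{lp} holds for coarse Lipschitz embeddings: the lower estimates pass by Theorem \ref{main}, but our proof of the upper estimates uses an equivalence.
\end{Remark}

\end{document}
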